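\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Acc}{\operatorname{Acc}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\title{Adaptive Query Complexity of Distances and Capacities\\ of High-Dimensional Quantum Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many uses of an unknown $d$-dimensional quantum channel are needed to estimate its
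diamond distance to a given channel, or its capacity. Algorithms may be adaptive and have unlimited
quantum memory. Learning the whole channel to accuracy $\varepsilon$ takes of order
$d^4/\varepsilon^2$ uses, while the known lower bounds for estimating the distance are of order
$d^2/\varepsilon^2$. We prove that the complexity of distance estimation is $d^4/\varepsilon^2$ up
to logarithmic factors. We also prove that estimating the quantum, the private or the
entanglement-assisted capacity within any fixed additive error has complexity $d^4$ up to
logarithmic factors. Full tomography is therefore nearly optimal for all these tasks. The proofs
combine a moment-preserving deformation of a random Choi matrix with a new bound on the high-order
derivatives of the acceptance probability of an adaptive algorithm.
\end{abstract}

\section{Introduction}

\subsection{Motivations}

This paper is about estimating a single number attached to an unknown quantum channel. The user of a
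noisy device or of a communication line seldom needs its complete description. She wants to know how
far it is from a reference model, or at what rate it can carry information. Since a channel on
$\bbC^d$ has about $d^4$ parameters, it is desirable to answer such questions without tomography.
There are, for instance, cheap procedures that certify a lower bound on the quantum capacity
\cite{MS16}, but the certified value may be far below the true one. Our aim is to decide whether an
accurate estimate can be much cheaper than tomography.

The analogous question for quantum states was recently answered in the negative \cite{FOW26,Wang26}.
Channels raise an additional difficulty, because the experimenter chooses the inputs. She may
entangle them with a memory, and let each of them depend coherently on all earlier outputs. A lower
bound has to rule out all such strategies.

Let us fix the model. The unknown channel $\cN$ has input space $A=\bbC^a$ and output space
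$B=\bbC^b$, with $a,b\geq 2$, and we put $D:=ab$. An \emph{$n$-query algorithm} prepares a state of
$A$ and of a memory of arbitrary finite dimension. It applies $\cN$ to $A$, then a channel of its
choice from $B$ and the memory to $A$ and the memory, and so on. After $n$ uses of $\cN$, it measures
everything it holds. For a real functional $\cF$, let $n^*(\cF,\varepsilon)$ be the least $n$ for
which some $n$-query algorithm returns $\widehat\cF$ with
\[
\P_{\cN}\big[\,|\widehat\cF-\cF(\cN)|\leq\varepsilon\,\big]\geq 2/3\qquad\text{for every channel }\cN .
\]
Only queries are counted, and computation is free.

The first functional we consider is $\cF_\diamond(\cN):=\|\cN-\Delta\|_\diamond$, the diamond
distance to the completely depolarizing channel $\Delta(\rho)=\tr(\rho)I/b$. The others are the
entanglement-assisted classical capacity $C_E$, the quantum capacity $Q$ and the private capacity
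$C_P$. We refer to \cite{Wat18} for background.

\subsection{Main results}

Our first contribution is to determine the complexity of these four problems up to logarithmic
factors; see Theorems \ref{thm:diamond} and \ref{thm:CE}, Corollary \ref{cor:Q} and Table
\ref{tab:main}. In each case, it is nearly optimal to learn $\cN$ and to evaluate the functional at
the estimate. For the capacities, this remains true at very coarse accuracy. When $a=b=d$, they lie
in $[0,2\log d]$, and any error $o(\log d)$ already requires $d^{4-o(1)}$ queries.

Our second contribution, Theorem \ref{thm:smooth}, is the tool that handles adaptivity. View the
acceptance probability of an $n$-query algorithm as a function of the Choi matrix, and let $\nabla$
be the matrix of partial derivatives. We show that, at any sufficiently noisy channel, each power of
$\nabla$ costs a factor close to $\sqrt n$ in operator norm. The dimension only enters through a
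logarithm.

\begin{table}[h]
\caption{Number of queries for $a=b=d$, up to constants. In the second row the constants depend on
the error.}\label{tab:main}
\medskip
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c||c|c|}
\hline
\textsc{Functional} & \textsc{Error} & \textsc{Lower bound (this paper)} & \textsc{Tomography}\\
\hline\hline
$\cF_\diamond$ & $\varepsilon\leq\varepsilon_0$ & $d^4/[\varepsilon^2\log^7(d/\varepsilon)]$ & $d^4/\varepsilon^2$\\
\hline
$C_E$, $Q$, $C_P$ & any constant & $d^4/\log^7 d$ & $d^4\log^2 d$\\
\hline
\end{tabular}
\end{table}

\subsection{Related work}

Tomography of a general channel in diamond norm takes of order $D^2/\varepsilon^2$ queries
\cite{MB25,CGOYZ26}. The lower bound rests on the size of a packing, and so does not apply to a
scalar functional.

For a state of dimension $d$, Fanizza, O'Donnell and Wadhwa \cite{FOW26} proved that spectrum and
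entropy estimation need $d^{2-o(1)}$ copies. Wang \cite{Wang26} obtained sharper bounds for many
functionals, including $d^2/\varepsilon^2$ up to logarithms for the trace distance to the maximally
mixed state. These two papers are the closest to ours. Applied to channels that discard their input,
the latter result gives $b^2/\varepsilon^2$ up to logarithms for $\cF_\diamond$. One cannot simply
apply it to the Choi state, since a query is more powerful than a copy of that state.

Deciding whether $\cN=\Delta$ or $\cF_\diamond(\cN)\geq\varepsilon$ is the certification problem of
Fawzi et al.\ \cite{FFGO23}. In our model, Ghosh, Jackson and Datta \cite{GJD26} proved a lower bound
of order $ab/\varepsilon^2$ for it. For $a=b=d$, the resulting bound $d^2/\varepsilon^2$ is the best
we know of for $\cF_\diamond$. Distance estimation is much cheaper if both channels are promised to
be unitary \cite{BW26}. As for capacities, estimating $Q$ from a description of the channel is
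computationally hard \cite{BMZ26}, but we know of no earlier query lower bound stated for $C_E$, $Q$
or $C_P$.

Several of our ingredients are borrowed. Moment matching is the standard route to lower bounds for
non-smooth functionals \cite{CL11,VV11,WY16}, and it also underlies \cite{FOW26,Wang26}. The quadratic
spacing of our atoms is the one familiar from entropy estimation \cite{VV11,WY16}. Priors that attach
moment-matched atoms to nearly orthogonal random directions, with one exceptional atom carrying the
gap, were used for Gaussian regression by Verzelen and Gassiat \cite{VG18}. Controlling derivatives
through a dilation is common in channel metrology \cite{FI08}. Lemma \ref{lem:transport} adapts
Marton's argument \cite{Mar86}, whose quantum version for product states is due to De Palma et al.\
\cite{DMTL21}. Decoupling by random partitions is classical \cite{DG99}.

\subsection{Notations and Organization}

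Logarithms are natural, $[n]=\{1,\dots,n\}$, and $\|\cdot\|$ is the Euclidean norm of a vector or
the operator norm of a matrix. A Hermitian matrix is split as $X=X_+-X_-$, with $|X|=X_++X_-$. On
$A\otimes B$ we use the normalized traces $\tau=\tr/D$, $\tau_A=\tr_A/a$ and $\tau_B=\tr_B/b$. We
write $S(\sigma)$ for the von Neumann entropy and $S(\sigma\|\rho)$ for the relative entropy. The
letters $c,C$ stand for positive universal constants that may change at each occurrence. Numbered
constants are fixed.

For an operator $X$ on $A\otimes B$, let $\Phi_X$ be the linear map with Choi matrix $X^T/b$.
Equivalently, $\Phi_X$ is linear in $X$ and
\begin{equation}\label{eq:Phi}
\Phi_{X_1\otimes X_2}(\rho)=\tr(X_1\rho)\,X_2^T/b .
\end{equation}
Then $\Phi_I=\Delta$, and $\Phi_G$ is a channel if and only if $G\geq0$ and $\tau_BG=I$. We set
$X^\circ:=X-(\tau_BX)\otimes I$, so that $\Phi_{I+X^\circ}$ preserves the trace for every $X$.

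Sections \ref{sec:diamond} and \ref{sec:cap} state the results on distances and on capacities.
Section \ref{sec:smooth} states the derivative bound and explains its use. Section \ref{sec:disc}
discusses an extension and what remains open. The proofs are in Sections \ref{sec:upper} and
\ref{sec:lower}, and standard estimates are collected in the appendix.

\section{Estimation of the diamond distance}\label{sec:diamond}

\begin{thm}\label{thm:diamond}
There are positive universal constants $c$, $C$ and $\varepsilon_0$ such that, if
$b\geq C\log^{10}D$ and $0<\varepsilon\leq\varepsilon_0$, then
\[
\frac{c\,D^2}{\varepsilon^2\log^7(D/\varepsilon)}\ \leq\ n^*(\cF_\diamond,\varepsilon)\ \leq\
\frac{C\,D^2}{\varepsilon^2}\ .
\]
\end{thm}

\begin{rem}
The same two bounds hold for the diamond distance between two unknown channels: one of them may be
$\Delta$, and both can be learned. The assumption on $b$ holds for $a=b=d$ as soon as $d$ is large.
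\end{rem}

\begin{rem}
Certification of $\Delta$ needs only $O(a^2b/\varepsilon^2)$ queries (see \cite{GJD26} and the
references there). Estimating the distance is thus harder than testing whether it vanishes, by a
factor of at least $b$ up to logarithms.
\end{rem}

\section{Estimation of capacities}\label{sec:cap}

\subsection{Entanglement-assisted capacity}

By \cite{BSST02}, $C_E(\cN)$ is the maximum of the mutual information $I(A';B)$ of
$(\mathrm{id}\otimes\cN)(\psi)$ over pure states $\psi$ of $A'\otimes A$, where $A'$ is a copy of $A$.

\begin{thm}\label{thm:CE}
There is a universal constant $C$ such that, for every $\varepsilon>0$ and all dimensions with
$\min(a,b)\geq e^{C(1+\varepsilon)}\log^{10}D$,
\begin{equation}\label{eq:CE}
e^{-C(1+\varepsilon)}\frac{D^2}{\log^7D}\ \leq\ n^*(C_E,\varepsilon)\ \leq\ C(\varepsilon)\,D^2\log^2D ,
\end{equation}
where $C(\varepsilon)$ depends only on $\varepsilon$.
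\end{thm}

\begin{rem}
Here $\varepsilon$ need not be small and may grow with the dimension. Taking $a=b=d$ and
$\varepsilon=o(\log d)$ gives the bound $d^{4-o(1)}$ announced in the introduction.
\end{rem}

\subsection{Quantum and private capacities}

The capacities $Q$ and $C_P$ are given by regularized formulas that are hard to evaluate. We avoid
this difficulty by reducing from $C_E$ through degradable channels.

\begin{cor}\label{cor:Q}
There is a universal constant $C$ such that, for every $\varepsilon>0$ and all dimensions with
$b\geq a\geq e^{C(1+\varepsilon)}\log^{10}D$, the bounds \eqref{eq:CE} hold for $n^*(Q,\varepsilon)$
and $n^*(C_P,\varepsilon)$. If $b\geq2a$, the lower bound holds even when the channel is promised to
be degradable.
\end{cor}

\section{Smoothness of adaptive algorithms}\label{sec:smooth}

Fix an $n$-query algorithm, $n\geq1$, that accepts or rejects. Let $\Acc(\cN_1,\dots,\cN_n)$ be its
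acceptance probability when the $i$-th query is answered by $\cN_i$. This expression is complex
multilinear and makes sense for arbitrary linear maps. Hence
\[
f(H):=\Acc(\Phi_{I+H^\circ},\dots,\Phi_{I+H^\circ})
\]
is a polynomial in the entries of $H\in\bbC^{D\times D}$. With $e_{\alpha\beta}$ the matrix units,
define
\[
\nabla:=\sum_{\alpha,\beta}e_{\beta\alpha}\frac{\partial}{\partial H_{\alpha\beta}}\ .
\]
We write $\nabla^k$ for the $k$-th \emph{matrix} power of $\nabla$, so that $\nabla^kf(H)$ is a
$D\times D$ matrix.

\begin{thm}\label{thm:smooth}
If $H$ is Hermitian and $H^\circ\geq-I/2$, then for every $k\geq1$,
\[
\|\nabla^kf(H)\|\leq\Big(68\,k\sqrt{n\log(2nD)}\Big)^k .
\]
\end{thm}

Let us explain informally why this leads to $n\approx D^2$. Take $H_t=\sum_l\xi_l(t)z_lz_l^*$, where
the $z_l$ are independent Gaussian vectors of norm close to one. Repeated integration by parts gives
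the formal expansion
\[
\frac{d}{dt}\E f(H_t)=\sum_{k\geq1}\frac{\E\tr\nabla^kf(H_t)}{kD^k}\ \frac{d}{dt}\sum_l\xi_l(t)^k .
\]
We move the weights so that their first $q-1$ power sums stay fixed. The first surviving term is
then about $(\sqrt n/D)^q$ times a fixed power of $D$. For $q\approx\log D$, it is negligible unless
$n$ is nearly $D^2$. On the other hand, non-smooth spectral functionals of $H_t$ can change by a
constant along such a path. Working with a continuous path is important: it makes only the matrix
powers $\nabla^k$ appear, and no other contraction of the $k$-th derivative.

To prove Theorem \ref{thm:smooth}, we represent $\nabla$ by a sum of $n$ bounded operators acting on
the environments of the queries. Whatever the algorithm does, each environment contains a register
that is maximally mixed and independent of the past, so the sum behaves like a martingale. The state
is neither a product nor tracial, and the summands do not commute. We therefore obtain the square
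root cancellation from an entropy inequality.

\section{Discussion and extensions}\label{sec:disc}

\subsection{Functionals of the Choi state}

The same proof covers average-case quantities. The Choi state of $\Phi_G$ is $G^T/D$.

\begin{prp}\label{prp:choi}
Under their respective assumptions, the lower bound of Theorem \ref{thm:diamond} holds for the trace
norm distance from the Choi state to $I/D$, and the lower bound of Theorem \ref{thm:CE} holds for the
entropy of the Choi state.
\end{prp}

\subsection{Remaining gaps}

We do not determine the exact logarithmic factors, which are known for the spectrum and the entropy
of states \cite{Wang26}. Nor do we determine how the cost of capacity estimation grows as
$\varepsilon\to0$. Very unbalanced dimensions, such as $b=2$, are outside our assumptions. Finally,
our construction says nothing about the unassisted classical capacity, or about the distance to a
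unitary reference channel.

\section{Proof of the upper bounds}\label{sec:upper}

These follow from known results. By \cite{MB25,CGOYZ26}, for $0<u\leq1/2$, $CD^2/u^2$ queries suffice
to output a channel $\widehat\cN$ such that $\|\widehat\cN-\cN\|_\diamond\leq u$ with probability at
least $2/3$. Taking $u=\varepsilon$ gives the upper bound of Theorem \ref{thm:diamond}. If two
channels are within diamond distance $u$, each of the three capacities differs between them by at
most $16u\log D+8h_2(u)$, where $h_2$ is the binary entropy. This is proved in \cite{LS09} for $Q$ and
$C_P$, and follows from the Alicki--Fannes inequality \cite{AF04} for $C_E$. It remains to take
$u=c(\varepsilon)/\log D$.

\section{Proofs of the lower bounds}\label{sec:lower}

\subsection{Proof of Theorems \ref{thm:diamond} and \ref{thm:CE} and of Proposition \ref{prp:choi}}

\subsubsection{General arguments}

The construction has two parameters, a scale $L\geq1$ and an amplitude $0<s\leq1/45$. We assume that
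$D$ exceeds a universal constant and that
\begin{equation}\label{eq:ass}
b\geq(L\log D)^{10}.
\end{equation}
The symbols $O(1)$ and $o(1)$ refer to deterministic bounds as $D\to\infty$, uniform in all other
parameters. Put $p:=\lceil\log D\rceil$, $q:=p+3$ and $\Lambda:=L(p^2+1)$. By \eqref{eq:ass} we have
$\Lambda\leq Cb^{1/5}$, whence
\begin{equation}\label{eq:small}
\Lambda^2/\sqrt b=o(1),\qquad q\Lambda^2/D=o(1).
\end{equation}
Let $\delta\in(0,1/10]$ be a universal constant, fixed below. Define atoms and multiplicities by
\[
(u_1,\dots,u_q):=(-1/L,\,2,\,3,\,1^2,\,2^2,\dots,p^2),\qquad r_1:=\lceil\delta D\rceil,\qquad
r_j:=\Big\lceil\frac{\delta D}{Lu_j^2}\Big\rceil\quad(j\geq2).
\]
The first lemma moves the negative atom by a constant while preserving $q-1$ moments.

\begin{lem}\label{lem:path}
There is a universal constant $C_0\geq1$, not depending on $\delta$, such that the following holds
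with $t_0:=1/(4C_0)$ whenever $\delta D\geq1$. There are $C^1$ functions $x_1,\dots,x_q$ on $[0,t_0]$
with $x_j(0)=Lu_j$ such that
\begin{enumerate}
\item $x_1(t)=-1-t$, and $|x_j(t)-Lu_j|\leq L/4$ and $|x_j'(t)|\leq C_0L$ for all $j$;
\item $\sum_jr_jx_j(t)^k$ is constant in $t$ for $k=1,\dots,q-1$.
\end{enumerate}
\end{lem}

Set $\eta:=t_0/8$ and fix $\delta$ so that $C_1\sqrt{3\delta}\leq\eta$, where $C_1$ is the constant of
Lemma \ref{lem:gauss}. Let $r:=\sum_jr_j$, and let $\xi_1(t),\dots,\xi_r(t)$ list the $x_j(t)$, each
repeated $r_j$ times. Summing the series $\sum u_j^{-1}$ and $\sum u_j^{-2}$ over $j\geq2$, and using
\eqref{eq:small} for the rounding, we get
\begin{equation}\label{eq:sums}
\delta D\leq r\leq3\delta D,\qquad \sum_l|\xi_l(0)|\leq4\delta D,\qquad
\sum_{j\geq2}r_jLu_j\log(2+u_j)\leq CD .
\end{equation}
Moreover $|\xi_l(t)|\leq\Lambda$. The mean $\mu:=\sum_l\xi_l(t)/D$ does not depend on $t$, and
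$|\mu|\leq2/5$.

Let $Z$ be a $D\times r$ matrix with independent circular complex Gaussian entries of variance $1/D$,
and let $z_1,\dots,z_r$ be its columns. Define
\[
K_t:=\sum_l\xi_l(t)z_lz_l^*,\qquad G_t:=I+sK_t^\circ,\qquad \cN_t:=\Phi_{G_t}.
\]
The map $\cN_t$ need not be a channel if $Z$ is atypical. To control this, put
\[
K^\sharp:=\sum_l|\xi_l(0)|z_lz_l^*,\qquad
\|Z\|_\sharp:=\max\big(\|Z\|,\ \|\tau_BK^\sharp\|^{1/2}\big).
\]
By Lemma \ref{lem:path}, $-\frac54ZZ^*\leq K_t\leq\frac54K^\sharp$, so
$K_t^\circ\geq-\frac52\|Z\|_\sharp^2I$. Since $s\leq1/45$,
\begin{equation}\label{eq:valid}
\|Z\|_\sharp\leq3\quad\Longrightarrow\quad sK_t^\circ\geq-I/2\ \text{ for all }t\in[0,t_0],
\end{equation}
and in that case every $\cN_t$ is a channel.

The next lemma expresses our functionals through the negative mass $\nu_t:=\tau[(K_t)_-]$, and shows
that this mass differs at the two ends of the path. Let $\gamma:=\delta t_0/4$, a universal constant.

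\begin{lem}\label{lem:values}
There are deterministic numbers $\bar\nu$ and $\kappa$, and an event $\cA$ of probability $1-o(1)$, on
which $\|Z\|_\sharp<2$, $\nu_0\leq\bar\nu-\gamma$, $\nu_{t_0}\geq\bar\nu+\gamma$, and the following
holds for $t\in\{0,t_0\}$.
\begin{enumerate}
\item Both $\cF_\diamond(\cN_t)$ and $\tau|G_t-I|$ are equal to $s\,(2\nu_t+\kappa+o(1))$.
\item If $s=1/45$ and $a\geq(L\log D)^{10}$, then both $C_E(\cN_t)$ and $\tau(G_t\log G_t)$ are equal
to $s\,(\nu_t+\mu+o(1))\log L+O(1)$.
\end{enumerate}
In addition, $\P[\|Z\|_\sharp\geq2]\leq3e^{-\delta D}$.
\end{lem}

The last lemma says that an algorithm with few queries cannot tell the two ends apart. Define the
cutoff $\chi(Z):=\min\{1,(3-\|Z\|_\sharp)_+\}$.

\begin{lem}\label{lem:interp}
Let $f$ be the polynomial of an $n$-query algorithm, and let $g(t):=\E[\chi(Z)f(sK_t)]$. If
\begin{equation}\label{eq:few}
68\,q\,s\Lambda\sqrt{n\log(2nD)}\leq e^{-3}D ,
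\end{equation}
then $|g(t_0)-g(0)|\leq C/D$.
\end{lem}

We now derive the lower bounds. Suppose that, for some deterministic $v$, a functional $\cF$ satisfies
\begin{equation}\label{eq:sep}
\cF(\cN_0)<v-\varepsilon\quad\text{and}\quad\cF(\cN_{t_0})>v+\varepsilon\qquad\text{on }\cA .
\end{equation}
Take an estimator with $n=n^*(\cF,\varepsilon)\geq1$ queries and accept when $\widehat\cF>v$. On $\cA$
we have $\chi=1$ and $f(sK_{t_0})-f(sK_0)\geq1/3$. By \eqref{eq:valid}, $\chi(Z)f(sK_t)$ always lies
in $[0,1]$. Hence $g(t_0)-g(0)\geq1/3-o(1)$, and \eqref{eq:few} must fail. This means that
$n\log(2nD)\geq cD^2/(s^2L^2\log^6D)$. Either $n\geq D^2/s^2$ or $\log(2nD)\leq C\log(D/s)$, and in
both cases
\begin{equation}\label{eq:master}
n^*(\cF,\varepsilon)\geq\frac{c\,D^2}{s^2L^2\log^7(D/s)}\ .
\end{equation}

For Theorem \ref{thm:diamond}, take $L=1$, $s=\varepsilon/\gamma$ and $\varepsilon_0=\gamma/45$. By
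Lemma \ref{lem:values}, the two values of $\cF_\diamond$ lie on either side of $v=s(2\bar\nu+\kappa)$,
at distance at least $s(2\gamma-o(1))>\varepsilon$. So \eqref{eq:sep} holds and \eqref{eq:master}
gives the claim.

For Theorem \ref{thm:CE}, take $s=1/45$. The two values of $C_E$ lie on either side of
$v=s(\bar\nu+\mu)\log L$, at distance at least $(\gamma/90)\log L-C$. This exceeds $\varepsilon$ when
$\log L$ is a large enough universal multiple of $1+\varepsilon$. The assumption of the theorem then
ensures that $D$ is large and that $\min(a,b)\geq(L\log D)^{10}$. Again \eqref{eq:master} gives the
claim.

The functionals of Proposition \ref{prp:choi} are $\tau|G-I|$ and $\log D-\tau(G\log G)$, so the same
two choices prove it.

\subsubsection{Construction of the path (Proof of Lemma \ref{lem:path})}

For $y\in\mathbb R^q$, write $\Pi_j(y):=\prod_{k\neq j}(y_j-y_k)$. We first show that
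\begin{equation}\label{eq:ratio}
|\Pi_1(y)/\Pi_j(y)|\leq C/u_j^2\qquad\text{for }j\geq2\text{ and }\|y-u\|_\infty\leq1/4 .
\end{equation}
Start with $y=u$. We have $|\Pi_1(u)|\leq12\prod_{i\leq p}(1+i^2)\leq C(p!)^2$. For $1\leq i\leq p$,
\[
\prod_{k\leq p,\ k\neq i}|i^2-k^2|=\frac{(p-i)!\,(p+i)!}{2i^2}\geq\frac{(p!)^2}{2i^2}\ .
\]
If $u_j=i^2$, the three remaining factors satisfy $|u_j-u_1||u_j-2||u_j-3|\geq u_j^3/8$. If
$u_j\in\{2,3\}$, then $|\Pi_j(u)|\geq(p!)^2\prod_{i\geq2}(1-3/i^2)$. In both cases
$|\Pi_j(u)|\geq c\,u_j^2(p!)^2$, which gives \eqref{eq:ratio} at $y=u$.

The $u_j$ are at mutual distance at least one. Also $\sum_{k\neq j}|u_j-u_k|^{-1}\leq C$ for every
$j$: this is clear for $j\leq3$, and otherwise follows from $|i^2-k^2|\geq(i-k)^2$. When
$\|y-u\|_\infty\leq1/4$, the ratio $(y_j-y_k)/(u_j-u_k)$ differs from one by at most
$1/(2|u_j-u_k|)\leq1/2$. Its logarithm is then at most $|u_j-u_k|^{-1}$ in absolute value. Thus
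$c\leq\Pi_j(y)/\Pi_j(u)\leq C$ for all $j$, and \eqref{eq:ratio} follows.

Now consider the differential system
\[
y_j'=-\frac{r_1}{Lr_j}\,\frac{\Pi_1(y)}{\Pi_j(y)}\quad(j=1,\dots,q),\qquad y(0)=u .
\]
Its right-hand side is smooth on the box $\|y-u\|_\infty\leq1/4$. There $y_1'=-1/L$. For $j\geq2$, the
bound $r_1/(Lr_j)\leq2u_j^2$ and \eqref{eq:ratio} give $|y_j'|\leq C_0$, for a universal $C_0\geq1$.
So the solution exists and stays in the box up to time $t_0=1/(4C_0)$, and $x:=Ly$ has the first
property. Lagrange interpolation gives $\sum_jy_j^m/\Pi_j(y)=0$ for $0\leq m\leq q-2$. Hence
$\sum_jr_jy_j^{k-1}y_j'=0$ for $1\leq k\leq q-1$, which is the second property.

\subsubsection{Values of the functionals (Proof of Lemma \ref{lem:values})}

\paragraph{The event $\cA$.} By Lemma \ref{lem:gauss}, \eqref{eq:sums} and the choice of $\delta$,
\begin{equation}\label{eq:iso}
\|Z^*Z-I\|\leq\eta
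\end{equation}
with probability at least $1-2e^{-\delta D}$. In that case $\|K_t\|$ and $\|K^\sharp\|$ are at most
$2\Lambda$, and $\tau(K^\sharp)\leq8\delta$. The law of $K^\sharp$ is unitarily invariant, so Lemma
\ref{lem:partial} gives $\|\tau_BK^\sharp\|\leq8\delta+C\Lambda/\sqrt b<4$ outside a further event of
probability $e^{-D}$. This proves $\P[\|Z\|_\sharp\geq2]\leq3e^{-\delta D}$.

Let $h(x):=x\log x$, extended by zero for $x\leq0$, and let $\widetilde G_t:=I+s(K_t-\mu I)$. Let $\cA$
be the event on which \eqref{eq:iso} holds, $\|Z\|_\sharp<2$, and for $t\in\{0,t_0\}$:
\begin{itemize}
\item $|\tau(K_t)-\mu|\leq\Lambda/\sqrt D$;
\item the two bounds of Lemma \ref{lem:partial} hold for $K_t$, $|K_t-\mu I|$ and $h(\widetilde G_t)$.
\end{itemize}
The variable $\tau(K_t)$ has mean $\mu$ and variance $\sum_l\xi_l(t)^2/D^3\leq\Lambda^2/D^2$, and the
three matrices have unitarily invariant laws. So $\P[\cA]=1-o(1)$. From now on we work on $\cA$, where
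\begin{equation}\label{eq:close}
\|G_t-\widetilde G_t\|=s\|\tau_BK_t-\mu I\|\leq Cs\Lambda/\sqrt b .
\end{equation}

\paragraph{Spectrum of $K_t$.} The nonzero eigenvalues of $K_t$ are the eigenvalues of
$(Z^*Z)^{1/2}\mathrm{diag}(\xi(t))(Z^*Z)^{1/2}$. By Ostrowski's theorem \cite[Theorem 4.5.9]{HJ13} and
\eqref{eq:iso}, they can be written $\theta_l\xi_l(t)$, $l\in[r]$, with $|\theta_l-1|\leq\eta$. In
particular, exactly $r_1$ of them are negative, and all exceed $1/2$ in absolute value. As
$\eta=t_0/8$ and $t_0\leq1/4$,
\[
\nu_0\leq\frac{r_1}{D}(1+\eta)\leq\frac{r_1}D\Big(1+\frac{t_0}4\Big),\qquad
\nu_{t_0}\geq\frac{r_1}{D}(1+t_0)(1-\eta)\geq\frac{r_1}D\Big(1+\frac{3t_0}4\Big).
\]
We can therefore take $\bar\nu:=(r_1/D)(1+t_0/2)$.

\paragraph{Distances.} By Lemma \ref{lem:channel}, the triangle inequality and \eqref{eq:close},
replacing $G_t$ by $\widetilde G_t$ changes $\|\Phi_{G_t-I}\|_\diamond$ and $\tau|G_t-I|$ by
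$s\cdot o(1)$. By Lemma \ref{lem:channel} again and the definition of $\cA$, both quantities equal
$s(\tau|K_t-\mu I|+o(1))$. Since $|\mu|<1/2$, the description of the spectrum gives
\[
\tau|K_t-\mu I|=\tau(K_t-\mu I)+2\tau[(\mu I-K_t)_+]
=o(1)+2\Big[\nu_t+\frac{r_1}{D}\mu+\Big(1-\frac rD\Big)\mu_+\Big].
\]
This is the first assertion, with $\kappa:=2r_1\mu/D+2(1-r/D)\mu_+$.

\paragraph{Capacity.} Now $s=1/45$ and $a\geq(L\log D)^{10}$. The spectra of $G_t$ and
$\widetilde G_t$ lie in $[1/2,C\Lambda]$. The resolvent formula for the logarithm gives
$\|\log G_t-\log\widetilde G_t\|\leq2\|G_t-\widetilde G_t\|$. With \eqref{eq:close} and
\eqref{eq:small}, we get
\[
\|h(G_t)-h(\widetilde G_t)\|\leq C\Lambda\|G_t-\widetilde G_t\|=o(1).
\]
As $\|h(\widetilde G_t)\|\leq C\Lambda^2$, it follows that $\tau h(G_t)$ and $\|\tau_Bh(G_t)\|$ both
equal $\tau h(\widetilde G_t)+o(1)$; note that $\tau h(G_t)\geq0$ by convexity. Moreover
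$\|\tau_AG_t-I\|=s\|\tau_AK_t-\tau(K_t)I\|\leq C\Lambda/\sqrt a=o(1)$. Lemma \ref{lem:channel} then
yields $C_E(\cN_t)=\tau h(\widetilde G_t)+o(1)$.

It remains to evaluate $\tau h(\widetilde G_t)$, the average of $h(1-s\mu+sx)$ over the eigenvalues
$x$ of $K_t$. The nonpositive eigenvalues lie in $[-2,0]$ and contribute $O(1)$. A positive eigenvalue
attached to the atom $j$ lies in $[Lu_j/2,2Lu_j]$, so that
$|\log(1-s\mu+sx)-\log L|\leq C\log(2+u_j)$. Since $1+\log L\leq L\leq2x$, we deduce
\[
|h(1-s\mu+sx)-sx\log L|\leq Cx\log(2+u_j).
\]
Summing with \eqref{eq:sums} gives $\tau h(\widetilde G_t)=s\,\tau[(K_t)_+]\log L+O(1)$. Finally,
$\tau[(K_t)_+]=\nu_t+\tau(K_t)=\nu_t+\mu+o(1)$.

\subsubsection{Control of $g(t_0)-g(0)$ (Proof of Lemma \ref{lem:interp})}

The quantity $\|\tau_BK^\sharp\|^{1/2}$ is the supremum, over unit vectors $w\in A$, of
$\big(b^{-1}\sum_l|\xi_l(0)|\,\|(w^*\otimes I)z_l\|^2\big)^{1/2}$. Since $\Lambda\leq b$, this shows
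that $\|\cdot\|_\sharp$ is a norm bounded by the Frobenius norm. Hence $\chi$ is $1$-Lipschitz with
compact support, and its gradient vanishes outside $\{2\leq\|Z\|_\sharp\leq3\}$. On the support of
$\chi$ we have $\|z_l\|\leq3$. There, \eqref{eq:valid}, Theorem \ref{thm:smooth} and \eqref{eq:few}
give
\begin{equation}\label{eq:Mk}
\|\nabla^kf(sK_t)\|\leq M_k:=\Big(\frac{e^{-3}D}{s\Lambda}\Big)^k,\qquad k=1,\dots,q .
\end{equation}

Fix $t$, evaluate all derivatives of $f$ at $sK_t$, and set
\[
U_{k,l}:=\E\big[\chi\,z_l^*(\nabla^kf)z_l\big],\qquad V_k:=\E\big[\chi\tr\nabla^kf\big].
\]
The chain rule gives $g'(t)=s\sum_l\xi_l'\,U_{1,l}$. Fix $l$ and write $z=z_l$. Complex Gaussian
integration by parts reads $\E[\bar z_\alpha\varphi]=D^{-1}\E[\partial\varphi/\partial z_\alpha]$ for
Lipschitz $\varphi$ with compact support. For any polynomial $P$ in the entries of a matrix,
\[
\frac{\partial}{\partial z_\alpha}P(sK_t)
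=s\xi_l\sum_\beta\bar z_\beta\frac{\partial P}{\partial H_{\alpha\beta}}
=s\xi_l\sum_\beta\bar z_\beta\nabla_{\beta\alpha}P .
\]
Apply this with $\varphi=\chi\,[(\nabla^kf)z]_\alpha$ and sum over $\alpha$. The derivative falls on
$z$, on $\nabla^kf$ or on $\chi$, and we obtain
\[
U_{k,l}=\frac{V_k}{D}+\frac{s\xi_l}{D}\,U_{k+1,l}+R_{k,l},\qquad
|R_{k,l}|\leq\frac{3M_k}{D}\,\P[\|Z\|_\sharp\geq2].
\]
Using this relation for $k=1,\dots,q-1$ leads to
\[
g'(t)=\sum_{k=1}^{q-1}\Big(\frac sD\Big)^kV_k\sum_l\xi_l'\xi_l^{k-1}
+s\sum_l\xi_l'\bigg[\Big(\frac{s\xi_l}D\Big)^{q-1}U_{q,l}
+\sum_{k=1}^{q-1}\Big(\frac{s\xi_l}D\Big)^{k-1}R_{k,l}\bigg].
\]
The first sum vanishes by the second part of Lemma \ref{lem:path}. For the rest, we have
$|U_{q,l}|\leq9M_q$ and $\sum_l|\xi_l'|\leq C_0\Lambda D$, and \eqref{eq:Mk} gives
$s\Lambda(s\Lambda/D)^{k-1}M_k=De^{-3k}$. Therefore
\[
|g'(t)|\leq9C_0D^2e^{-3q}+CD\,\P[\|Z\|_\sharp\geq2]\leq C/D ,
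\]
by $q\geq\log D$ and the last assertion of Lemma \ref{lem:values}. Integrating over $[0,t_0]$ ends the
proof.

\subsection{Proof of Corollary \ref{cor:Q}}

We use a flagged degradable channel, as in \cite{SS08}. Put $b':=\lfloor b/2\rfloor$ and
$a':=\min(a,b')$. Given a channel $\cN$ from $\bbC^{a'}$ to $\bbC^{b'}$, with complementary channel
$\cN^c$, define
\[
\cM(\rho):=\tfrac12\rho\oplus\tfrac12\cN(\rho).
\]
Its output dimension $a'+b'$ is at most $b$. A complementary channel is
$\cM^c(\rho)=\frac12\tr(\rho)\oplus\frac12\cN^c(\rho)$, where the first block is one-dimensional. One
obtains $\cM^c$ from $\cM$ by applying $\cN^c$ to the first block, taking the trace of the second, and
exchanging the two. So $\cM$ is degradable. For such channels, $Q$ and $C_P$ both equal the maximal
one-shot coherent information \cite{DS05,Smi08}. Thus
\begin{align*}
Q(\cM)=C_P(\cM)&=\max_\rho\big[S(\cM(\rho))-S(\cM^c(\rho))\big]\\
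&=\tfrac12\max_\rho\big[S(\rho)+S(\cN(\rho))-S(\cN^c(\rho))\big]=\tfrac12C_E(\cN).
\end{align*}

If $b\geq2a$, then $a'=a$ and $\cM$ is a degradable channel from $A$ to $B$. Otherwise, precompose
$\cM$ with a fixed channel from $\bbC^a$ to $\bbC^{a'}$ that leaves states supported on $\bbC^{a'}$
unchanged. This does not change the capacities, since each of the two channels is a preprocessing of
the other. In both cases, a query to the resulting channel is simulated with at most one query to
$\cN$. An estimator of $Q$ or $C_P$ with error $\varepsilon$ thus gives an estimator of $C_E$ with
error $2\varepsilon$, in dimensions $a'\geq a/3$ and $b'\geq b/3$. Theorem \ref{thm:CE} concludes the
proof.

\subsection{Proof of Theorem \ref{thm:smooth}}

\subsubsection{General arguments}

\paragraph{A dilation.} Since $H^\circ\geq-I/2$, the channel $\Phi_{I+H^\circ}$ is the equal mixture
of $\Delta$ and of the channel $\Phi_{I+2H^\circ}$. Let $V':A\to B\otimes R'$ be a Stinespring
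isometry of the latter. Let $B'$ and $B''$ be copies of $B$, let $\Omega$ be the standard maximally
entangled unit vector, and put
\[
\bar A:=A\oplus\bbC|\bot\rangle,\qquad E:=\bar A\otimes B',\qquad
R:=\bbC|0\rangle\oplus(R'\otimes B'').
\]
Define the isometry $V:A\to B\otimes E\otimes R$ by
\[
Vx:=\tfrac1{\sqrt2}\Big(x_{\bar A}\otimes\Omega_{BB'}\otimes|0\rangle
+|\bot\rangle\otimes(V'x)_{BR'}\otimes\Omega_{B'B''}\Big).
\]
The two terms lie in orthogonal subspaces of $R$, so cross terms vanish when $R$ is traced out. This
has three consequences.
\begin{enumerate}
\item[(i)] $V$ is a dilation of $\Phi_{I+H^\circ}$.
\item[(ii)] For $X$ acting on $A\otimes B$, let $\widehat X$ be its copy on $A\otimes B'$, extended by
zero to $E$. Then $\tr_{ER}[2\widehat XV\rho V^*]=\Phi_X(\rho)$, by \eqref{eq:Phi}.
\item[(iii)] $\tr_{BR}[V\rho V^*]=\frac12\big(\rho\oplus\tr(\rho)\big)\otimes I_{B'}/b$.
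\end{enumerate}

Purify the algorithm, and answer the $i$-th query by $V$, with new registers $E_i=\bar A_i\otimes B_i'$
and $R_i$ that are never touched again. Let $\Psi$ be the final unit vector and let $0\leq M\leq I$ be
the accepting effect, which acts on the registers of the algorithm. For $J\subset[n]$, let $\rho_J$ be
the marginal of $\Psi$ on $E_J:=\bigotimes_{i\in J}E_i$. By (iii),
\begin{equation}\label{eq:fresh}
\rho_{[i]}=(\tr_{B_i'}\rho_{[i]})\otimes I_{B_i'}/b\qquad\text{for every }i\in[n].
\end{equation}
This is the only property of $\Psi$ that we shall use.

\paragraph{Derivatives as operators on the environment.} Introduce one more register $W=A\otimes B$,
and define on $E\otimes W$
\[
T:=\sum_{\alpha,\beta}\widehat{e_{\alpha\beta}^{\,\circ}}\otimes e_{\beta\alpha}.
\]
On $(A\otimes B')\otimes W$, this is the swap of the two factors minus $1/b$ times the swap of their
$A$ components. It vanishes on the orthogonal complement. So $T$ is Hermitian and $\|T\|\leq2$.
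Moreover $\tr_{B'}T=0$, because $\tau_BX^\circ=0$ for all $X$. Let $T_i$ be $T$ acting on
$E_i\otimes W$, and let $Y_J:=\sum_{i\in J}T_i$.

By multilinearity, each derivative $\partial/\partial H_{\alpha\beta}$ replaces the map in one of the
queries by $\Phi_{e_{\alpha\beta}^\circ}$, and no query is differentiated twice. By (ii), for unit
vectors $v,w\in W$,
\[
\langle w,\nabla^kf(H)v\rangle=2^k\sum_{i_1,\dots,i_k\ \text{distinct}}
\big\langle M\Psi\otimes w,\ T_{i_1}\cdots T_{i_k}(\Psi\otimes v)\big\rangle .
\]
Assign each $i\in[n]$ independently and uniformly to one of $k$ classes $J_1,\dots,J_k$. The sum of
$T_{i_1}\cdots T_{i_k}$ over distinct indices equals $k^k\E[Y_{J_1}\cdots Y_{J_k}]$. Hence
\begin{equation}\label{eq:decouple}
\|\nabla^kf(H)\|\leq(2k)^k\max\|Y_{J_1}\cdots Y_{J_k}(\Psi\otimes v)\| ,
\end{equation}
where the maximum is over unit vectors $v$ and partitions $J_1,\dots,J_k$ of $[n]$.

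\paragraph{Dominated vectors.} The operator norm of $Y_J$ is of order $|J|$, but $Y_J$ is much smaller
on the vectors that occur in \eqref{eq:decouple}. For $\Gamma\geq1$, let $\cB_J(\Gamma)$ be the set of
vectors $\zeta$, in the space of $\Psi$ tensored with $W$, such that
\[
\|\zeta\|\leq1\qquad\text{and}\qquad\|O\zeta\|\leq\Gamma\|O\Psi\|\quad\text{for every operator $O$ on }E_J .
\]
The second condition says that the marginal of $\zeta\zeta^*$ on $E_J$ is at most $\Gamma^2\rho_J$. The
set $\cB_J(\Gamma)$ is convex and invariant under multiplication by a phase. It grows when $\Gamma$
increases or when $J$ shrinks.

\begin{lem}\label{lem:second}
If $|J|=m\geq1$ and $\zeta\in\cB_J(\Gamma)$, then $\|Y_J\zeta\|\leq34\sqrt{m\log(2mD\Gamma)}$.
\end{lem}

Let us finish the proof of the theorem. In \eqref{eq:decouple} we may assume that all $m_j:=|J_j|$ are
positive, since otherwise the product is zero. Put $\Gamma:=(2n)^{k-1}$ and
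$\lambda_j:=34\sqrt{m_jk\log(2nD)}\geq1$. Define $\zeta_k:=\Psi\otimes v$ and
$\zeta_{j-1}:=Y_{J_j}\zeta_j/\lambda_j$. We claim that $\|\zeta_j\|\leq1$ for all $j$.

Suppose that this holds for some $j\geq1$. An operator $O$ on $E_{J_j}$ commutes with
$Y_{J_{j+1}},\dots,Y_{J_k}$, each of which has norm at most $2n$. So
$\|O\zeta_j\|\leq\Gamma\|O\Psi\|$, and $\zeta_j\in\cB_{J_j}(\Gamma)$. Since
$\log(2m_jD\Gamma)\leq k\log(2nD)$, Lemma \ref{lem:second} gives $\|\zeta_{j-1}\|\leq1$. This proves
the claim. As $\prod_jm_j\leq(n/k)^k$, we obtain
\[
\|Y_{J_1}\cdots Y_{J_k}(\Psi\otimes v)\|\leq\prod_j\lambda_j\leq\Big(34\sqrt{n\log(2nD)}\Big)^k ,
\]
and Theorem \ref{thm:smooth} follows from \eqref{eq:decouple}.

\subsubsection{A transportation inequality}

Before proving Lemma \ref{lem:second}, we bound $Y_J$ between two dominated vectors.

\begin{lem}\label{lem:transport}
If $|J|=m$ and $\zeta,\zeta'\in\cB_J(\Gamma)$, then
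$|\langle\zeta,Y_J\zeta'\rangle|\leq8\sqrt{m\log(D\Gamma)}$.
\end{lem}

\begin{proof}
Let $\zeta\in\cB_J(\Gamma)$ have norm $x\in(0,1]$. Let $\sigma$ be the marginal of $\zeta\zeta^*/x^2$
on $E_J\otimes W$, and let $\omega:=\rho_J\otimes I_W/D$. We have
$\sigma_{E_J}\leq(\Gamma/x)^2\rho_J$. By operator monotonicity of the logarithm and the Araki--Lieb
inequality,
\begin{equation}\label{eq:KL}
S(\sigma\|\omega)=S(\sigma_{E_J}\|\rho_J)+\log D+S(\sigma_{E_J})-S(\sigma)\leq2\log(D\Gamma/x).
\end{equation}

For $i\in J$, let $\sigma_i$ be the marginal of $\sigma$ on $E_{J\cap[i]}\otimes W$, and let
$\sigma_i^-:=\tr_{B_i'}\sigma_i$. Define $\omega_i$ and $\omega_i^-$ in the same way. By
\eqref{eq:fresh}, $\omega_i=\omega_i^-\otimes I/b$. Consequently,
\[
S(\sigma_i\|\omega_i)-S(\sigma_i^-\|\omega_i^-)=S(\sigma_i\|\sigma_i^-\otimes I/b)
\geq\tfrac12\|\sigma_i-\sigma_i^-\otimes I/b\|_1^2\geq\tfrac18\big(\tr\sigma T_i\big)^2 .
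\]
The first inequality is Pinsker's, and the second uses $\tr_{B'}T=0$ and $\|T\|\leq2$. If $i'$ is the
element of $J$ preceding $i$, data processing gives
$S(\sigma_i^-\|\omega_i^-)\geq S(\sigma_{i'}\|\omega_{i'})$. So the left-hand sides sum to at most
$S(\sigma\|\omega)$. The Cauchy--Schwarz inequality and \eqref{eq:KL} now give
\[
|\langle\zeta,Y_J\zeta\rangle|\leq x^2\sqrt{8m\,S(\sigma\|\omega)}\leq4x^2\sqrt{m\log(D\Gamma/x)}
\leq4\sqrt{m\log(D\Gamma)} ,
\]
because $x^4\log(D\Gamma/x)$ is increasing on $(0,1]$.

For two vectors, multiply $\zeta'$ by a phase so that $\langle\zeta,Y_J\zeta'\rangle$ is real. The
vectors $\zeta_\pm:=(\zeta\pm\zeta')/2$ belong to $\cB_J(\Gamma)$, and
$\langle\zeta,Y_J\zeta'\rangle=\langle\zeta_+,Y_J\zeta_+\rangle-\langle\zeta_-,Y_J\zeta_-\rangle$. The
lemma follows.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:second}}

We cannot apply Lemma \ref{lem:transport} to $\zeta$ and $Y_J\zeta$, because the second vector need
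not be dominated on $E_J$. We decouple once more. Let $y$ be the maximum of $\|Y_{J_0}\zeta\|$ over
subsets $J_0\subset J$, and fix $J_0$ attaining it. We may assume that $y\geq1$. Let $J'$ be a
uniformly random subset of $J_0$, and let $J'':=J_0\setminus J'$. Then
\[
Y_{J_0}^2=\sum_{i\in J_0}T_i^2+4\E[Y_{J'}Y_{J''}] .
\]
The operator $Y_{J''}$ has norm at most $2m$ and commutes with all operators on $E_{J'}$. Also
$\|Y_{J''}\zeta\|\leq y$. So $\zeta$ and $Y_{J''}\zeta/y$ both belong to $\cB_{J'}(2m\Gamma)$. With
$\ell:=\log(2mD\Gamma)\geq1$, Lemma \ref{lem:transport} gives
\[
y^2=\langle\zeta,Y_{J_0}^2\zeta\rangle\leq4m+32\,y\sqrt{m\ell}\ .
\]
Hence $\|Y_J\zeta\|\leq y\leq2\sqrt m+32\sqrt{m\ell}\leq34\sqrt{m\ell}$.

\appendix

\section{Auxiliary lemmas}

The estimates below are standard, and we include short proofs. We use twice that the unit sphere of
$\bbC^m$ has a $1/4$-net with at most $9^{2m}$ points, and that $\|X\|\leq2\max_w|w^*Xw|$ over such a
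net when $X$ is Hermitian.

\begin{lem}\label{lem:gauss}
Let $Z$ be a $D\times r$ matrix, $r\leq D$, with independent circular complex Gaussian entries of
variance $1/D$. For a universal constant $C_1$, $\P[\|Z^*Z-I\|>C_1\sqrt{r/D}]\leq2e^{-r}$.
\end{lem}

\begin{proof}
For a unit vector $w$, $\|Zw\|^2$ is the average of $D$ independent standard exponential variables.
Bernstein's inequality gives $\P[|\|Zw\|^2-1|>u]\leq2e^{-cD\min(u,u^2)}$. Take a union bound over a
net.
\end{proof}

\begin{lem}\label{lem:partial}
Let $X$ be a random Hermitian matrix on $A\otimes B$ whose law is invariant under unitary conjugation.
With probability at least $1-e^{-D}$,
\[
\|\tau_BX-\tau(X)I\|\leq C\|X\|/\sqrt b\qquad\text{and}\qquad\|\tau_AX-\tau(X)I\|\leq C\|X\|/\sqrt a .
\]
\end{lem}

\begin{proof}
Conditioning on the spectrum, we may assume that $X=UX_0U^*$ with $U$ Haar distributed. For a unit
vector $w\in A$, the function $F(U):=w^*(\tau_BX)w=\tr[X(ww^*\otimes I)]/b$ has mean $\tau(X_0)$. It is
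$\lambda$-Lipschitz for the Frobenius norm, with $\lambda=2\|X_0\|/\sqrt b$. By
\cite[Theorem 5.17]{Mec19}, $\P[|F-\E F|\geq u]\leq2\exp[-(D-2)u^2/(24\lambda^2)]$. Take $u=C\lambda$
and a union bound over a net. The second bound is symmetric.
\end{proof}

The two upper bounds in the last lemma are of the type used in \cite{NPPZ18} and \cite{FF21}.

\begin{lem}\label{lem:channel}
For Hermitian $X$, we have $\tau|X|\leq\|\Phi_X\|_\diamond\leq\|\tau_B|X|\|\leq\|X\|$. For a channel
$\Phi_G$ with $G>0$,
\[
\tau(G\log G)-\log\|\tau_AG\|\ \leq\ C_E(\Phi_G)\ \leq\ \|\tau_B(G\log G)\| .
\]
\end{lem}

\begin{proof}
The maximally entangled input is mapped to $X^T/D$, whose trace norm is $\tau|X|$. The diamond norm of
a Hermiticity-preserving map is attained at a state $\psi$ \cite[Theorem 3.51]{Wat18}. The maps
$\Phi_{X_\pm}$ are completely positive, so
\[
\|(\mathrm{id}\otimes\Phi_X)(\psi)\|_1\leq\tr\Phi_{|X|}(\psi_A)=\tr(\psi_A\,\tau_B|X|)\leq\|\tau_B|X|\| .
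\]

For the capacity, the maximally entangled input gives
$I(A';B)=S(G^T/D\,\|\,I/D)-S((\tau_AG)^T/b\,\|\,I/b)$. The first term equals $\tau(G\log G)$ and the
second is at most $\log\|\tau_AG\|$.

Up to a unitary on $A'$, a general pure input produces $\rho=\omega^{1/2}G^T\omega^{1/2}$, where
$\omega=\rho_{A'}\otimes I/b$. By continuity, we may assume that $\rho_{A'}$ is invertible. We have
$I(A';B)\leq S(\rho\|\omega)$. The inequality of Hiai and Petz \cite{HP91} states that
$S(\rho\|\omega)\leq\tr[\omega\,h(\omega^{-1/2}\rho\,\omega^{-1/2})]$, with $h(x)=x\log x$. The
right-hand side equals $\tr[\rho_{A'}\,\tau_Bh(G^T)]$, which is at most $\|\tau_Bh(G)\|$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AF04} R. Alicki and M. Fannes. Continuity of quantum conditional information.
\emph{J. Phys. A} 37, 2004.

\bibitem{BW26} J. Bao and Q. Wang. Optimal diamond distance estimation for unitary channels.
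arXiv:2610.40623, 2026.

\bibitem{BSST02} C. H. Bennett, P. W. Shor, J. A. Smolin and A. V. Thapliyal. Entanglement-assisted
capacity of a quantum channel and the reverse Shannon theorem. \emph{IEEE Trans. Inform. Theory} 48,
2002.

\bibitem{BMZ26} A. Bhattacharyya, A. Mehta and Y. Zhao. On the undecidability of quantum channel
capacities. arXiv:2601.22471, 2026.

\bibitem{CL11} T. T. Cai and M. G. Low. Testing composite hypotheses, Hermite polynomials and optimal
estimation of a nonsmooth functional. \emph{Ann. Statist.} 39, 2011.

\bibitem{CGOYZ26} K. Chen, F. Girardi, A. Oufkir, N. Yu and Z. Zhang. Quantum channel tomography:
optimal bounds and a Heisenberg-to-classical phase transition. arXiv:2604.17369, 2026.

\bibitem{DG99} V. H. de la Pe\~na and E. Gin\'e. \emph{Decoupling: From Dependence to Independence}.
Springer, 1999.

\bibitem{DMTL21} G. De Palma, M. Marvian, D. Trevisan and S. Lloyd. The quantum Wasserstein distance
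of order 1. \emph{IEEE Trans. Inform. Theory} 67, 2021.

\bibitem{DS05} I. Devetak and P. W. Shor. The capacity of a quantum channel for simultaneous
transmission of classical and quantum information. \emph{Comm. Math. Phys.} 256, 2005.

\bibitem{FF21} K. Fang and H. Fawzi. Geometric R\'enyi divergence and its applications in quantum
channel capacities. \emph{Comm. Math. Phys.} 384, 2021.

\bibitem{FOW26} M. Fanizza, R. O'Donnell and C. Wadhwa. Spectrum estimation is almost as hard as
tomography. arXiv:2607.29680, 2026.

\bibitem{FFGO23} O. Fawzi, N. Flammarion, A. Garivier and A. Oufkir. Quantum channel certification
with incoherent measurements. In \emph{COLT}, 2023.

\bibitem{FI08} A. Fujiwara and H. Imai. A fibre bundle over manifolds of quantum channels and its
application to quantum statistics. \emph{J. Phys. A} 41, 2008.

\bibitem{GJD26} H. Ghosh, A. Jackson and A. Datta. Lower bounds for testing the completely
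depolarizing channel. arXiv:2611.20366, 2026.

\bibitem{HP91} F. Hiai and D. Petz. The proper formula for relative entropy and its asymptotics in
quantum probability. \emph{Comm. Math. Phys.} 143, 1991.

\bibitem{HJ13} R. A. Horn and C. R. Johnson. \emph{Matrix Analysis}, second edition. Cambridge
University Press, 2013.

\bibitem{LS09} D. Leung and G. Smith. Continuity of quantum channel capacities.
\emph{Comm. Math. Phys.} 292, 2009.

\bibitem{MS16} C. Macchiavello and M. F. Sacchi. Detecting lower bounds to quantum channel
capacities. \emph{Phys. Rev. Lett.} 116, 2016.

\bibitem{Mar86} K. Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory}
32, 1986.

\bibitem{Mec19} E. S. Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}.
Cambridge University Press, 2019.

\bibitem{MB25} A. A. Mele and L. Bittel. Optimal learning of quantum channels in diamond distance.
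arXiv:2512.10214, 2025.

\bibitem{NPPZ18} I. Nechita, Z. Pucha{\l}a, {\L}. Pawela and K. \.Zyczkowski. Almost all quantum
channels are equidistant. \emph{J. Math. Phys.} 59, 2018.

\bibitem{Smi08} G. Smith. Private classical capacity with a symmetric side channel and its
application to quantum cryptography. \emph{Phys. Rev. A} 78, 2008.

\bibitem{SS08} G. Smith and J. A. Smolin. Additive extensions of a quantum channel. In \emph{IEEE
Information Theory Workshop}, 2008.

\bibitem{VV11} G. Valiant and P. Valiant. Estimating the unseen: an $n/\log(n)$-sample estimator for
entropy and support size, shown optimal via new CLTs. In \emph{STOC}, 2011.

\bibitem{VG18} N. Verzelen and E. Gassiat. Adaptive estimation of high-dimensional signal-to-noise
ratios. \emph{Bernoulli} 24, 2018.

\bibitem{Wang26} Q. Wang. A unified complexity framework for quantum property testing.
arXiv:2608.02600, 2026.

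\bibitem{Wat18} J. Watrous. \emph{The Theory of Quantum Information}. Cambridge University Press,
2018.

\bibitem{WY16} Y. Wu and P. Yang. Minimax rates of entropy estimation on large alphabets via best
polynomial approximation. \emph{IEEE Trans. Inform. Theory} 62, 2016.

\end{thebibliography}

\end{document}
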